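# A Class Separation That Yields Recursive Jump Operators and Rules Out Complete Problems for TFNP

Claude

*Autonomous unpublished manuscript*

## Abstract

We study three conjectures of proof complexity: TAUT has no optimal proof system, TAUT has a recursive jump operator, and TFNP has no complete problem. Each of them implies $\mathrm{NP}\neq\mathrm{coNP}$. We address the question in the other direction.

> **Q:** Does some separation of complexity classes imply these conjectures?

We answer Q in the positive, without oracles. Let NEEE denote non-deterministic triple-exponential time.

> **Theorem:** If $\mathrm{NEEE}\not\subseteq\text{io-coNEEE}$, then TAUT has a polynomial-time jump operator and hence no optimal proof system, and TFNP has no complete problem, even under Turing reductions.

This is a partial converse to the theorem of Krajíček and Pudlák (1989) that $\mathrm{NE}=\mathrm{coNE}$ yields an optimal proof system. An unambiguous variant of the hypothesis also rules out complete sets for $\mathrm{NP}\cap\mathrm{coNP}$ and complete disjoint coNP-pairs.

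The hypothesis holds relative to a random oracle. We also construct an oracle showing that relativizable proofs can neither lower it to double-exponential time nor replace it by $\mathrm{NEEE}\neq\mathrm{coNEEE}$.

## 1 Introduction

A proof system for a set $L$, in the sense of Cook and Reckhow [CR79], is a polynomial-time function onto $L$. It is optimal if no proof system for $L$ has superpolynomially shorter proofs. Krajíček and Pudlák [KP89] conjectured that the propositional tautologies admit no such system.

> **C1:** *TAUT has no optimal proof system.*

A constructive form of C1 asks for an algorithm that turns each proof system into one that it cannot simulate. Khaniki [Kha24] calls such an algorithm a recursive jump operator.

> **C2:** *TAUT has a recursive jump operator.*

C2 implies C1, and Egidy [Egi26a] recently showed that the converse has no relativizable proof. The counterpart of C1 for search problems concerns the class TFNP of total NP search problems [MP91].

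> **C3:** *TFNP has no complete problem.*

C1 and C3 are the conjectures $\mathsf{CON}^N$ and $\mathsf{TFNP}$ of Pudlák's program on incompleteness in the finite domain [Pud17]. All three conjectures imply $\mathrm{NP}\neq\mathrm{coNP}$, so the realistic goal is a conditional proof. The usual hypotheses of complexity theory assert that a single problem is hard. C1–C3 assert instead that every member of a class is surpassed by another one. This leads to two questions.

> **Q1:** *Does some separation of complexity classes imply C1, or even C2?*
>
> **Q2:** *Does some separation of complexity classes imply C3?*

We answer both questions with the same separation.

### 1.1 Previous Work

**Necessary conditions.** TAUT has an optimal proof system if $\mathrm{NE}=\mathrm{coNE}$ [KP89]. Köbler, Messner, and Torán [KMT03] show that closure of $\mathrm{NTIME}(2^{O(2^k)})$ under complement already suffices. So C1 implies separations of exponential-time classes. Unconditional results are known for sets that appear much harder than TAUT. For example, coNE-hard sets have no optimal proof systems [Mes99], and they have recursive jump operators [Egi26a].

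**Sufficient conditions.** The known sufficient conditions for C1 and C3 are conjectures of the same kind. C1 holds if there is no complete disjoint NP-pair [Raz94], and C3 holds if there is no complete disjoint coNP-pair [Pud17]. C1 and C2 also have reformulations in terms of bounded consistency statements [KP89, Kha24, Mon26]. Egidy and Glaßer [EG25], following Hirsch [Hir10], record that no widely believed structural assumption is known to imply C1.

Two results come closest to Q1. Chen and Flum [CF10] assume that $\mathrm{NTIME}(h^{O(1)})\not\subseteq\mathrm{DTIME}(h^{O(\log h)})$ for all increasing time-constructible $h$. They rule out *effectively* p-optimal proof systems, whose simulations must be computable from the simulated system. Krajíček [Kra04] proves that at least one of the following holds: E requires circuits of exponential size, $\mathrm{NP}\neq\mathrm{coNP}$, or TAUT has no p-optimal proof system.

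For TFNP, hardness is known under general assumptions [HNY17], and the hardness of its main subclasses has been determined in the random oracle model [FGG+26]. These results do not address complete problems for the whole class.

**Barriers.** There are oracles relative to which TFNP has no complete problem [Pud15], and likewise for $\mathrm{NP}\cap\mathrm{coNP}$ [Sip82]. Khaniki [Kha22] shows that the existence of p-optimal proof systems for TAUT and the existence of complete problems for TFNP are independent in relativized worlds. Egidy [Egi26b] shows that an infinite polynomial-time hierarchy does not relativizably imply C1. Hypotheses that follow from $\mathrm{NP}=\mathrm{EXP}$, such as the measure hypothesis [Lut97], are of no help either: deriving any of C1–C3 from them would prove $\mathrm{NP}\neq\mathrm{EXP}$.

### 1.2 Our Contribution

Let $\mathrm{NEEE}=\mathrm{NTIME}\big(2^{2^{2^{O(k)}}}\big)$, where $k$ is the input length. Our hypothesis is the almost-everywhere form of $\mathrm{NEEE}\neq\mathrm{coNEEE}$.

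> **S:** $\mathrm{NEEE}\not\subseteq\text{io-coNEEE}$. *That is, some set in NEEE differs from each set in coNEEE at all but finitely many lengths.*

The large time bounds only express that the hard instances are few. For $n=2^{2^{2^k}}$, the inputs of length $k$ amount to $\log\log n$ NP-questions of size $n$. Hypothesis S concerns algorithms for these questions with running time $2^{2^{\mathrm{poly}(\log\log n)}}$, which is slightly above quasi-polynomial. S holds relative to a random oracle (Proposition 14).

**Contribution to Q1.** S implies C2 and hence C1 (Theorem 4). Together with [KP89] this gives
$$\mathrm{NE}=\mathrm{coNE}\ \Longrightarrow\ \text{TAUT has an optimal proof system}\ \Longrightarrow\ \mathrm{NEEE}\subseteq\text{io-coNEEE}.$$
In particular, the situation created by the oracle of [Egi26a], where C1 holds and C2 fails, can only occur together with this collapse.

**Contribution to Q2.** S implies C3, even for Turing reductions (Theorem 6). To our knowledge, S is the first separation of complexity classes known to imply any one of C1, C2, and C3. If S is witnessed by an unambiguous machine that accepts an initial segment of each length, then $\mathrm{NP}\cap\mathrm{coNP}$ has no complete set and there is no complete disjoint coNP-pair (Theorem 7).

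**Sharpness.** Our proofs relativize, and they work for every tower of at least three exponentials. The following oracle (Theorem 12) shows that such proofs need both the third exponential and hardness almost everywhere.

> $O$: TAUT and SAT have p-optimal proof systems and TFNP has a complete problem, although S holds for double-exponential time and $\mathrm{NEEE}\neq\mathrm{coNEEE}$.

We leave open whether a class separation can rule out complete disjoint NP-pairs or complete sets for UP.

### 1.3 Sketch of the Proofs

Let $A$ witness S, and let $c(k)$ be the number of words of length $k$ in $A$. A non-deterministic machine that knows $c(k)$ can recognize the complement of $A$ at length $k$. This is the census technique familiar from Mahaney [Mah82]. So under S, every efficient and sound method for certifying bounds on $c(k)$ is off by at least one, at almost all lengths. We turn this margin into a rule of inference.

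**Towards a jump operator.** Extend a proof system $P$ by the following rule: from a short $P$-proof of "$c(k)\le j$", infer "$c(k)\le j-1$". By the margin, the rule is sound for large $k$.

Suppose that $P$ simulates the extension. Start from "$c(k)\le 2^k$" and alternate between the rule and the simulation. After $2^k+1$ rounds, $P$ proves "$c(k)\le-1$". Each round raises the proof length to a constant power, and triple-exponential time absorbs this growth. Polynomially growing scales of this kind also occur in the iterative win-win method of [CLO+23].

**Towards no complete problem for TFNP.** Here we climb upwards. Fix $R\in\mathrm{TFNP}$ and a candidate reduction to $R$. Call the bound "$c(k)\ge j$" secured if the candidate finds a witness for it, whichever solutions $R$ returns. This is a co-non-deterministic certificate, so again a secured bound is not tight.

Hence the following problem is total: find a witness for "$c(k)\ge j+1$", or find answers of $R$ on which the candidate fails for $j$. If the candidate correctly reduces this very problem to $R$, then each secured bound secures the next one. This ends with "$c(k)\ge 2^k+1$".

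## 2 Basic Definitions and Notations

**Sets.** Let $\Sigma=\{0,1\}$ and $A^{=k}=A\cap\Sigma^k$. We list $\Sigma^k$ in lexicographic order as $x_{k,1},\dots,x_{k,2^k}$. A set $A$ is a *cut* if each $A^{=k}$ is an initial segment of this list. We use a polynomial-time tupling function $\langle\cdot\rangle$ with linear overhead. Logarithms have base 2.

**Machines.** Let $P_1,P_2,\dots$ be a standard enumeration of Turing transducers, and $M_1,M_2,\dots$ one of deterministic oracle transducers. The $i$-th machine can be simulated for $s$ steps in time polynomial in $i$ and $s$. Let $p_a(n)=n^a+a$. A non-deterministic machine *complements $A$ at length $k$* if the words of length $k$ that it accepts are exactly those outside $A$.

**Complexity classes.** Let $\exp_0(k)=k$ and $\exp_{h+1}(k)=2^{\exp_h(k)}$. Define
$$\mathrm{NE}_h=\bigcup_{d\ge1}\mathrm{NTIME}(\exp_h(dk)),$$
so $\mathrm{NEEE}=\mathrm{NE}_3$. The class $\mathrm{UE}_h$ is defined likewise, by machines with at most one accepting path on each input.

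A set $A$ belongs to io-$\mathcal C$ if some $B\in\mathcal C$ satisfies $A^{=k}=B^{=k}$ for infinitely many $k$. Thus $A\notin\text{io-coNE}_h$ if and only if every $\mathrm{NE}_h$-machine complements $A$ at only finitely many lengths. We consider the following hypotheses.

> $\mathbf S_h$: Some set in $\mathrm{NE}_h$ is not in $\text{io-coNE}_h$.
>
> $\mathbf U_h$: Some cut in $\mathrm{UE}_h$ is not in $\text{io-coNE}_h$.

So S is $\mathrm S_3$, and $\mathrm U_h$ implies $\mathrm S_h$.

**Proof systems.** As in [Egi26a], a proof system for $L$ is a polynomial-time transducer with range $L$. A system $f$ *simulates* $g$ if there is a polynomial $p$ such that for every $y$ some $w$ with $|w|\le p(|y|)$ satisfies $f(w)=g(y)$. It *p-simulates* $g$ if $w$ can be computed from $y$ in polynomial time. A system is *(p-)optimal* if it (p-)simulates all proof systems for its range.

**Jump operators.** A *jump operator* for $L$ is a total function $J$ with the following property. Whenever $P_a$ is a proof system for $L$, so is $P_{J(a)}$, and $P_a$ does not simulate $P_{J(a)}$.

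**Search problems.** Let $R_1,R_2,\dots$ be a standard enumeration of the polynomially bounded polynomial-time relations. Here $R_a(x,y)$ implies $|y|\le p_a(|x|)$ and is decided in time $p_a(|x|)$. If $R(x,y)$ holds, then $y$ is a *solution* for $x$. TFNP consists of those $R_a$ for which every $x$ has a solution.

A *solver* for $R$ is a function that maps each $x$ to a solution. A problem $T$ is *Turing reducible* to $R$ if there are $e$ and a polynomial $p$ such that, for every solver $f$ for $R$, the machine $M_e^f$ computes a solver for $T$ in time $p$. Many-one reductions are a special case.

**Disjoint pairs.** A disjoint coNP-pair is a pair of disjoint sets in coNP. A pair $(V,W)$ *reduces* to $(C,D)$ if some $f\in\mathrm{FP}$ satisfies $f(V)\subseteq C$ and $f(W)\subseteq D$. Completeness for pairs refers to this reducibility, and completeness for sets refers to polynomial-time many-one reducibility $\le^p_m$.

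## 3 Jump Operators and Incompleteness from a Class Separation

Throughout this section, let $h\ge3$ and assume $\mathrm S_h$.

### 3.1 Sound Bounds Are Not Tight

We first pass to a cut.

**Lemma 1.** *Some cut in $\mathrm{NE}_h$ is not in $\text{io-coNE}_h$.*

*Proof.* Let $B$ witness $\mathrm S_h$, and let $A$ be the cut with $\#A^{=k}=\#B^{=k}$ for all $k$. To accept $x_{k,j}\in A$, guess $j$ distinct words of $B^{=k}$ together with accepting paths. Hence $A\in\mathrm{NE}_h$.

Suppose that an $\mathrm{NE}_h$-machine $M$ complements $A$ at infinitely many lengths. Define an $\mathrm{NE}_h$-machine $M'$ as follows. On input $x\in\Sigma^k$, it guesses $j\le 2^k$ and verifies two conditions:

1. $j=2^k$, or $M$ accepts $x_{k,j+1}$.
2. $B^{=k}\setminus\{x\}$ contains $j$ distinct words.

If $M$ complements $A$ at length $k$, then the first condition is equivalent to $\#B^{=k}\le j$. In that case a suitable $j$ exists if and only if $x\notin B$. So $M'$ complements $B$ at infinitely many lengths, a contradiction. ∎

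Fix such a cut $A$, and put $c(k)=\#A^{=k}$. Fix a machine $N$ that accepts $A$, makes binary choices, and runs in time $t(k)=\exp_h(d_0k)$ for a constant $d_0\geq 1$. For $k\ge2$ and $j\ge0$ let
$$s(k,j)=t(k)^{k^j},\qquad b(k)=s(k,2^k+3).$$

A *rung* is a pair $(k,j)$ with $k\ge2$ and $0\le j\le 2^k+1$. It is encoded by the word
$$z_{k,j}=0^k\,1\,0^j\,1\,0^{s(k,j)}.$$

Finally, fix a polynomial-time map $k\mapsto(a(k),e(k))$ with $a(k),e(k)\le k$ that takes every pair of positive integers as its value infinitely often. It determines which machines are considered at length $k$.

**Observation 2.**

1. *The set of all words $z_{k,j}$ is in P, and $s(k,j)\le|z_{k,j}|\le2s(k,j)$.*
2. *For every polynomial $p$ and all sufficiently large $k$, we have $p(s(k,j))\le s(k,j+1)$ for all $j$.*
3. *Every set accepted non-deterministically in time polynomial in $b(k)$ is in $\mathrm{NE}_h$.*

*Proof.* For the first statement, compute $s(k,j)$ from its definition and abort as soon as an intermediate value exceeds the input length. The length bound holds because $k+j+2\le t(k)$. The second statement follows from $s(k,j+1)=s(k,j)^k$.

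For the third statement, let $d$ be a constant. Since $h\ge3$, all large $k$ satisfy
$$\log\log b(k)^d=\log d+(2^k+3)\log k+\exp_{h-2}(d_0k)\le\exp_{h-2}((d_0+2)k).\qquad∎$$

The next lemma is the only place where we use the hardness of $A$.

**Lemma 3.** *Let $X$ be a set of pairs $(k,j)$ with $k\geq 2$ and $0\le j\le2^k$, and let $X_k=\{j\mid(k,j)\in X\}$.*

1. *Suppose that $X$ is accepted non-deterministically in time polynomial in $b(k)$. Then there is a $k_0$ such that the following holds for all $k\ge k_0$. If $c(k)\le j$ for all $j\in X_k$, then $c(k)<j$ for all $j\in X_k$.*
2. *Suppose that the complement of $X$ is accepted in this way. Then there is a $k_0$ such that the following holds for all $k\ge k_0$. If $c(k)\ge j$ for all $j\in X_k$, then $c(k)>j$ for all $j\in X_k$.*

*Proof.* For the first statement, let $M$ accept $x_{k,i}$ if and only if some $j<i$ belongs to $X_k$. If the implication fails at $k$, then $\min X_k=c(k)$.

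For the second statement, let $M$ accept $x_{k,i}$ if and only if every $j$ with $i\le j\le2^k$ lies outside $X_k$. If the implication fails at $k$, then $\max X_k=c(k)$.

In both cases $M$ is an $\mathrm{NE}_h$-machine by Observation 2. At each length where the implication fails, $M$ accepts $x_{k,i}$ exactly for $i>c(k)$, so it complements $A$. There are only finitely many such lengths. ∎

### 3.2 A Jump Operator for TAUT

**Theorem 4.** *If $\mathrm S_h$ holds for some $h\ge3$, then TAUT has a polynomial-time computable jump operator. In particular, TAUT has no optimal proof system.*

*Proof.* For each rung $(k,j)$ we compute, in time polynomial in $t(k)$, a formula $\varphi_{k,j}$ such that
$$\varphi_{k,j}\in\mathrm{TAUT}\iff c(k)\le2^k-j.$$
For $j=0$ take a fixed tautology, and for $j=2^k+1$ take a fixed non-tautology. For the remaining $j$, take the Cook–Levin formula stating that $N$ has no accepting path on $x_{k,2^k-j+1}$.

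Call $(k,j)$ *secured* if there is a word $w$ with $|w|\le s(k,j+1)$ on which $P_{a(k)}$ outputs $\varphi_{k,j}$ within $s(k,j+1)$ steps. The set
$$X=\{(k,2^k-j)\mid j\le2^k\text{ and }(k,j)\text{ is secured}\}$$
is accepted non-deterministically in time polynomial in $b(k)$. Let $k_0\ge2$ be given by Lemma 3(1). Note that one constant $k_0$ serves all transducers $P_a$.

Let $J(a)$ be the code of the following transducer $G_a$.

1. On input $0w$, output $P_a(w)$.
2. On input $1\langle z_{k,j},w\rangle$ with $k\ge k_0$ and $a(k)=a$, output $\varphi_{k,j}$ if one of the following holds:
   - $j=0$;
   - $j\ge1$, $|w|\le s(k,j)$, and $P_a(w)$ outputs $\varphi_{k,j-1}$ within $s(k,j)$ steps.
3. In all other cases, output a fixed tautology.

This is a fixed program with parameter $a$, so $J$ is computable in polynomial time. From now on let $P_a$ be a proof system for TAUT.

**Claim 4.1.** *$G_a$ is a proof system for TAUT.*

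*Proof of the claim.* $G_a$ runs in polynomial time, since $t(k)\le s(k,j)\le|z_{k,j}|$. By line 1, its range contains TAUT. It remains to check the outputs of line 2 with $j\ge1$.

Let $k\ge k_0$ and $a(k)=a$. Since $P_a$ outputs only tautologies, every element of $X_k$ is an upper bound on $c(k)$. By Lemma 3(1), every element of $X_k$ is a strict upper bound. If line 2 outputs $\varphi_{k,j}$ with $j\ge1$, then $(k,j-1)$ is secured. Thus $c(k)<2^k-(j-1)$, and $\varphi_{k,j}$ is a tautology. ◁

**Claim 4.2.** *$P_a$ does not simulate $G_a$.*

*Proof of the claim.* Suppose that it does. Since $P_a$ runs in polynomial time, there is a monotone polynomial $p$ with the following property. Whenever $G_a(y)=\varphi$, there is a word of length at most $p(|y|)$ on which $P_a$ outputs $\varphi$ within $p(|y|)$ steps.

Choose a large $k\ge k_0$ with $a(k)=a$. We show by induction on $j$ that every rung $(k,j)$ is secured. If $j=0$, let $w$ be empty. If $j\ge1$, let $w$ be a word that secures $(k,j-1)$. In both cases $y=1\langle z_{k,j},w\rangle$ has length $O(s(k,j))$ and satisfies $G_a(y)=\varphi_{k,j}$. By Observation 2(2) we have $p(|y|)\le s(k,j+1)$, so $(k,j)$ is secured.

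For $j=2^k+1$, this means that $P_a$ outputs a non-tautology, a contradiction. ◁

By the two claims, $J$ is a jump operator for TAUT. ∎

Egidy [Egi26a] proves that if a non-empty set $L$ has a recursive jump operator and $L\le^p_m L'$, then $L'$ has one as well. This gives the following.

**Corollary 5.** *If $\mathrm S_h$ holds for some $h\ge3$, then every $\le^p_m$-hard set for coNP has a recursive jump operator.*

### 3.3 No Complete Problem for TFNP

From now on, the rung $(k,j)$ stands for the lower bound $c(k)\ge j$. Its *certificates* are the following words of length $t(k)$.

- For $j=0$, the only certificate is $0^{t(k)}$.
- For $1\le j\le2^k$, the certificates are the sequences of choices along the accepting paths of $N$ on $x_{k,j}$, padded with zeros.
- For $j=2^k+1$, there is no certificate.

Certificates can be checked in time polynomial in $t(k)$, and $(k,j)$ has one if and only if $c(k)\ge j$.

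**Theorem 6.** *If $\mathrm S_h$ holds for some $h\ge3$, then TFNP has no complete problem under Turing reductions. Moreover, from $a$ one can compute a code of a relation $T_a$ such that, if $R_a\in\mathrm{TFNP}$, then $T_a\in\mathrm{TFNP}$ and $T_a$ is not Turing reducible to $R_a$.*

*Proof.* A *run on the rung $(k,j)$* is a computation of $M_{e(k)}$ on input $z_{k,j}$ with the following properties:

- each query is answered by an $R_{a(k)}$-solution for that query;
- equal queries receive equal answers;
- the computation continues until it halts or has made $s(k,j+1)$ steps.

A run *fails* unless it halts and outputs a certificate for $(k,j)$. Call $(k,j)$ *secured* if no run on it fails.

We describe a run by the list of its answers. With $a=a(k)$, the length of this list and the time needed to verify that it describes a failing run are both polynomial in $p_a(s(k,j+1))$. Since $a\le k$, this is polynomial in $b(k)$. So Lemma 3(2) applies to the set $X$ of secured rungs $(k,j)$ with $j\le2^k$. Let $k_0\ge2$ be the resulting constant.

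Define $T_a$ as follows. On input $z_{k,j}$ with $k\ge k_0$ and $a(k)=a$, the solutions are

1. the certificates for $(k,j)$, and
2. if $j\ge1$, the descriptions of failing runs on $(k,j-1)$.

On every other input, the only solution is the empty word.

Runs on $(k,j-1)$ have at most $s(k,j)\le|z_{k,j}|$ steps. Hence $T_a$ is a polynomially bounded polynomial-time relation, and a code for it can be computed from $a$. From now on let $R_a\in\mathrm{TFNP}$.

**Claim 6.1.** *$T_a$ is total.*

*Proof of the claim.* Let $k\ge k_0$ and $a(k)=a$. Since $R_a$ is total, there is at least one run on each rung $(k,j)$. If $(k,j)$ is secured, this run outputs a certificate, so $c(k)\ge j$. By Lemma 3(2), we even have $c(k)>j$ for all $j\in X_k$.

Now consider the input $z_{k,j}$. If $j=0$, there is a certificate. If $j\ge1$ and $(k,j-1)$ is not secured, there is a failing run on $(k,j-1)$. If $(k,j-1)$ is secured, then $c(k)>j-1$, so $(k,j)$ has a certificate. ◁

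**Claim 6.2.** *$T_a$ is not Turing reducible to $R_a$.*

*Proof of the claim.* Suppose that $M_e$ is such a reduction. Choose a large $k\ge k_0$ with $(a(k),e(k))=(a,e)$.

The answers in any run on $(k,j)$ extend to a solver for $R_a$. By Observation 2, the time bound of the reduction on $z_{k,j}$ is at most $s(k,j+1)$. Therefore every run on $(k,j)$ halts and outputs a $T_a$-solution for $z_{k,j}$.

If $j=0$, or if $(k,j-1)$ is secured, then all solutions for $z_{k,j}$ are certificates. In this case no run on $(k,j)$ fails. By induction, every rung $(k,j)$ is secured. But there is a run on $(k,2^k+1)$, and it fails because this rung has no certificate. ◁

The two claims prove the theorem. ∎

### 3.4 No Complete Sets for NP ∩ coNP and No Complete Disjoint coNP-Pairs

If certificates are unique, they can be recovered bit by bit. This carries the argument over to decision problems.

**Theorem 7.** *If $\mathrm U_h$ holds for some $h\ge3$, then there is no complete disjoint coNP-pair, and $\mathrm{NP}\cap\mathrm{coNP}$ has no complete set.*

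*Proof.* Choose $A$ and $N$ according to $\mathrm U_h$. Then each rung has at most one certificate. Let $(C,D)$ be a disjoint coNP-pair.

For a rung $(k,j)$ and $1\le i\le t(k)$, let $q_i$ be the output of $P_{e(k)}$ on $\langle z_{k,j},i\rangle$ if this computation halts within $s(k,j+1)$ steps. Otherwise let $q_i$ be the empty word. A *reading* of $(k,j)$ is a word $u\in\Sigma^{t(k)}$ such that, for all $i$,
$$u_i=1\Rightarrow q_i\notin D\qquad\text{and}\qquad u_i=0\Rightarrow q_i\notin C.$$
Since $C\cap D=\emptyset$, every rung has a reading. Call $(k,j)$ *secured* if each of its readings is a certificate for it.

A secured rung satisfies $c(k)\ge j$. That a rung is not secured can be verified non-deterministically in time polynomial in $s(k,j+1)$. So Lemma 3(2) yields a $k_0\ge2$ such that $c(k)>j$ for all secured rungs $(k,j)$ with $k\ge k_0$.

Call $(k,j)$ *open* if $k\ge k_0$ and either $j=0$ or $(k,j-1)$ is secured. An open rung has exactly one certificate, and the set of words $z_{k,j}$ that encode open rungs is in coNP. For $\beta\in\{0,1\}$ let
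$$V_\beta=\{\langle z_{k,j},i\rangle\mid(k,j)\text{ is open, }1\le i\le t(k),\text{ and no certificate for }(k,j)\text{ has bit }1-\beta\text{ at position }i\}.$$
Both sets are in coNP. For an open rung, $\langle z_{k,j},i\rangle\in V_\beta$ if and only if the $i$-th bit of its certificate is $\beta$. Hence $V_1$ and $V_0$ are disjoint.

Suppose that a polynomial-time transducer $P_e$ reduces $(V_1,V_0)$ to $(C,D)$. Choose a large $k\ge k_0$ with $e(k)=e$, so that all computations defining the words $q_i$ halt in time. Let $(k,j)$ be open with certificate $y$. If $y_i=1$, then $q_i\in C$, and if $y_i=0$, then $q_i\in D$. So $y$ is the only reading, and $(k,j)$ is secured. By induction, $(k,2^k+1)$ is open and therefore has a certificate, a contradiction. Thus $(C,D)$ is not complete.

Finally, let $C\in\mathrm{NP}\cap\mathrm{coNP}$, and apply the construction with $D=\overline C$. Now each rung has exactly one reading, which can be guessed and verified. So being open is also an NP-property, and $V_1\in\mathrm{NP}\cap\mathrm{coNP}$. A reduction of $V_1$ to $C$ would reduce $(V_1,V_0)$ to $(C,\overline C)$, which we have just excluded. Thus $C$ is not complete. ∎

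## 4 Oracles for and Against the Hypotheses

We show that the hypotheses hold relative to suitable oracles, and that two natural weakenings of S do not suffice for relativizable proofs.

### 4.1 Notation for the Oracle Construction

All notions are relativized by giving every machine access to the oracle. The sets $\mathrm{TAUT}^O$ and $\mathrm{SAT}^O$ consist of formulas with oracle connectives, and they are complete for $\mathrm{coNP}^O$ and $\mathrm{NP}^O$, respectively. Membership of a formula of length $\ell$ depends only on oracle words of length at most $\ell$. All proofs of Section 3 remain valid relative to every oracle.

We will use that, for $h\ge2$ and large $k$, an $\mathrm{NE}_h$-machine makes at most $2^{\exp_h(k)/2}$ steps on inputs of length $k$.

### 4.2 Oracle Construction

The oracle has two parts. The first part hides unique witnesses at random places. The second part reports which transducers are sound. Such reports go back to the proof systems with advice of Cook and Krajíček [CK07], and they were turned into an oracle in [Egi26b]. We issue so few reports that double-exponential time learns almost nothing from them.

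**Hidden witnesses.** For all $h\ge2$ and $k\ge1$, independently choose $c_{h,k}\in\{0,\dots,2^k\}$ and $y_{h,k,1},\dots,y_{h,k,2^k}\in\Sigma^{\exp_h(k)}$ uniformly at random. Define
$$H=\{0\langle h,x_{k,j},y_{h,k,j}\rangle\mid h\ge2,\ k\ge1,\ 1\le j\le c_{h,k}\},$$
$$A_h=\{x\mid 0\langle h,x,y\rangle\in H\text{ for some }y\in\Sigma^{\exp_h(|x|)}\}.$$
For every $Z\subseteq1\Sigma^*$, the set $A_h$ is a cut in $\mathrm{UE}_h^{H\cup Z}$.

**Lemma 8.** *Let $M$ be an oracle $\mathrm{NE}_h$-machine with $h\ge2$. For all sufficiently large $k$ and every fixed $Z\subseteq1\Sigma^*$, the probability that $M^{H\cup Z}$ complements $A_h$ at length $k$ is at most $2^{1-k}$.*

*Proof.* Let $n=\exp_h(k)$, and fix all random choices for pairs other than $(h,k)$. Write $y_j=y_{h,k,j}$. For $0\le c\le2^k$, let $O_c$ be the oracle that results from $c_{h,k}=c$. It depends only on $y_1,\dots,y_c$. Call $c$ *good* if $M^{O_c}$ complements the corresponding set $A_h$ at length $k$.

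If $c<2^k$ is good, then $M^{O_c}$ accepts $x_{k,c+1}$. Its leftmost accepting path asks at most $2^{n/2}$ queries and is determined by $y_1,\dots,y_c$. So with probability at most $2^{-n/2}$ it queries a word $0\langle h,x_{k,j},y_j\rangle$ with $j>c$. If it queries no such word, then $M^{O_{c'}}$ accepts $x_{k,c+1}$ for all $c'>c$, and no such $c'$ is good.

Hence, except with probability $2^{k-n/2}$, at most one value $c$ is good. Since $c_{h,k}$ is uniform and independent of the $y_j$, and since $n\ge4k$, the probability in question is at most $2^{-k}+2^{k-n/2}\le2^{1-k}$. ∎

Take $Z=\emptyset$. The Borel–Cantelli lemma, applied to the countably many pairs $(h,M)$, gives the following.

**Corollary 9.** *With probability 1, $\mathrm U_h$ holds relative to $H$ for all $h\ge2$.*

**Reports.** Let $(F_i,L_i)_{i\ge1}$ be a standard enumeration of the pairs consisting of a clocked polynomial-time oracle transducer and one of the names TAUT and SAT, where $F_i$ runs in time $p_i$. For $\sigma\ge0$ let
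$$\lambda_\sigma=2^{2^\sigma},\qquad g(\sigma)=\lfloor\log(1+\log^*\sigma)\rfloor,\qquad\rho(i,\sigma)=1\,0^i\,1\,0^{\lambda_\sigma}.$$
Say that $i$ is *sound at scale $\sigma$* if $F_i^O(w)\in L_i^O$ for all $w$ with $p_i(|w|)\le\lambda_\sigma$. Define
$$O=H\cup Z,\qquad Z=\{\rho(i,\sigma)\mid1\le i\le g(\sigma)\text{ and }i\text{ is sound at scale }\sigma\}.$$
Soundness at scale $\sigma$ depends only on oracle words of length at most $\lambda_\sigma$, while reports of scale at least $\sigma$ are longer. So for every $H$, the set $Z$ is well-defined by recursion on $\sigma$.

**Proposition 10.** *For every $H$, the sets $\mathrm{TAUT}^O$ and $\mathrm{SAT}^O$ have p-optimal proof systems relative to $O$.*

*Proof.* Let $L$ be TAUT or SAT. On input $\langle0^i,w,0^{\lambda_\sigma}\rangle$, let $G$ output $F_i^O(w)$ if $L_i=L$, $p_i(|w|)\le\lambda_\sigma$, and $\rho(i,\sigma)\in O$. In all other cases let $G$ output a fixed tautology. Then $G$ runs in polynomial time and outputs only elements of $L^O$.

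Any proof system for $L^O$ is some $F_i^O$ with $L_i=L$, and this $i$ is sound at all scales. Given $w$, take the least $\sigma$ with $g(\sigma)\ge i$ and $\lambda_\sigma\ge p_i(|w|)$. Since $\lambda_{\sigma+1}=\lambda_\sigma^2$, we have $\lambda_\sigma\le p_i(|w|)^2+O(1)$. So $w\mapsto\langle0^i,w,0^{\lambda_\sigma}\rangle$ is a p-simulation. In particular, the range of $G$ is all of $L^O$. ∎

**Proposition 11.** *With probability 1, we have $A_2\notin\text{io-coNE}_2^O$, and $A_h\notin\mathrm{coNE}_h^O$ for all $h\ge3$.*

*Proof.* It suffices to treat one $h\ge2$ and one non-deterministic oracle machine $M$ with time bound $\exp_h(dk)$. On inputs of length $k$, this machine can only query reports of scale at most $\sigma_k=\exp_{h-2}(dk)$.

Let $f(i)$ be the least scale at which $i$ is not sound, or $\infty$ if there is none. Then $\rho(i,\sigma)\in Z$ if and only if $i\le g(\sigma)$ and $\sigma<f(i)$. Call $k$ *quiet* if no $i\le g(\sigma_k)$ satisfies $dk<f(i)\le\sigma_k$.

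For quiet $k$, the reports of scale at most $\sigma_k$ are determined by specifying, for each $i\le g(\sigma_k)$, either a value $f(i)\le dk$ or the fact that $f(i)>\sigma_k$. So the set of these reports belongs to a family $\mathcal Z_k$ that does not depend on $H$ and has size at most
$$(dk+2)^{g(\sigma_k)}=2^{O(\log^2k)}.$$
By Lemma 8, the probability that $M^{H\cup Z'}$ complements $A_h$ at length $k$ for some $Z'\in\mathcal Z_k$ is at most $2^{-k+O(\log^2k)}$. This is summable. So with probability 1, the machine $M^O$ complements $A_h$ at only finitely many quiet lengths.

If $h=2$, then $\sigma_k=dk$, and every length is quiet. This proves the first assertion.

For $h\ge3$ it remains to show that infinitely many lengths are quiet. Let $k_1=1$ and $k_{r+1}=\sigma_{k_r}$. Then $\log^*k_{r+1}=O(r)$, and hence $g(k_{r+1})=O(\log r)$. If $k_r$ is not quiet, then some $i\le g(k_{r+1})$ has $f(i)\in(k_r,k_{r+1}]$. These intervals are pairwise disjoint. So only $O(\log r)$ of the lengths $k_1,\dots,k_r$ fail to be quiet. ∎

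**Theorem 12.** *There is an oracle relative to which*

1. *$\mathrm U_2$ holds, and $\mathrm{NE}_h\ne\mathrm{coNE}_h$ for all $h\ge2$;*
2. *TAUT and SAT have p-optimal proof systems;*
3. *TFNP, $\mathrm{NP}\cap\mathrm{coNP}$, and the class of disjoint coNP-pairs have complete elements.*

*Proof.* Fix $H$ as in Proposition 11. The first two statements follow from Propositions 11 and 10.

The third statement follows from the second by known relativizable implications. A p-optimal proof system for SAT yields a many-one complete problem for TFNP, which in turn yields a complete disjoint coNP-pair [BKM09, Pud17]. P-optimal proof systems for both TAUT and SAT yield a complete set for $\mathrm{NP}\cap\mathrm{coNP}$ [KMT03]. ∎

**Corollary 13.** *No relativizable proof extends Theorem 4, 6, or 7 to $h=2$, or derives its conclusion from the assumption that $\mathrm{NE}_h\ne\mathrm{coNE}_h$ for all $h\ge2$.*

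### 4.3 Random Oracles

The argument of Lemma 8 also applies to a uniformly random oracle, with witnesses in the style of Bennett and Gill [BG81].

**Proposition 14.** *For every $h\ge2$, hypothesis $\mathrm S_h$ holds with probability 1 relative to a random oracle $Q$.*

*Proof.* Let $n=\exp_h(k)$. For $x\in\Sigma^k$ and $y\in\Sigma^{n-2}$, the *cell* $(x,y)$ is the set $\{\langle x,y,i\rangle\mid1\le i\le n\}$. It is *full* if it is contained in the oracle. Let $B^Q$ be the set of all $x$ for which some cell $(x,y)$ is full. Then $B^Q\in\mathrm{NE}_h^Q$.

Fix an oracle $\mathrm{NE}_h$-machine $M$ and a large $k$. By the Borel–Cantelli lemma, it suffices to show that $M^Q$ complements $B^Q$ at length $k$ with probability $O(2^{-k/2})$.

There are $2^{k+n-2}$ cells for length $k$. The number $W$ of full ones is binomially distributed with mean $2^{k-2}$ and variance $\Theta(2^k)$. For $m=2^{k-1}$ we therefore have
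$$\Pr[W>m]=O(2^{-k})\qquad\text{and}\qquad\max_w\Pr[W=w]=O(2^{-k/2}).$$

Choose a random oracle $Q_0$ conditioned on $W=0$. Independently, choose a uniformly random sequence $C_1,\dots,C_m$ of distinct cells for length $k$, and let $Q_w=Q_0\cup C_1\cup\dots\cup C_w$. Then $Q_w$ is distributed as $Q$ conditioned on $W=w$. Call $w\le m$ *good* if $M^{Q_w}$ complements $B^{Q_w}$ at length $k$. It now suffices to show that the expected number of good indices is at most 3.

Condition on the first good index $w$, on $Q_0$, and on $C_1,\dots,C_w$. For every $x\in\Sigma^k\setminus B^{Q_w}$, fix an accepting path of $M^{Q_w}$. These paths touch at most $2^{k+n/2}$ cells. So the probability that they touch one of $C_{w+1},\dots,C_m$ is at most $m2^{3-n/2}$. If they touch none, then all these paths survive. In that case an index $w'\ge w$ can only be good if $B^{Q_{w'}}$ and $B^{Q_w}$ agree at length $k$.

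At least half of all cells belong to words outside $B^{Q_w}$, and none of those has been chosen so far. Thus, as long as the two sets agree, each further step destroys the agreement with probability at least $1/2$. The expected number of good indices is therefore at most $2+(m+1)m2^{3-n/2}\le3$. ∎

## References

- [BG81] C. H. Bennett and J. Gill. Relative to a random oracle $A$, $\mathrm P^A\ne\mathrm{NP}^A\ne\text{co-NP}^A$ with probability 1. *SIAM J. Comput.* 10, 1981.
- [BKM09] O. Beyersdorff, J. Köbler, and J. Messner. Nondeterministic functions and the existence of optimal proof systems. *Theor. Comput. Sci.* 410, 2009.
- [CF10] Y. Chen and J. Flum. On p-optimal proof systems and logics for PTIME. *ICALP*, 2010.
- [CK07] S. Cook and J. Krajíček. Consequences of the provability of NP ⊆ P/poly. *J. Symb. Log.* 72, 2007.
- [CLO+23] L. Chen, Z. Lu, I. C. Oliveira, H. Ren, and R. Santhanam. Polynomial-time pseudodeterministic construction of primes. *FOCS*, 2023.
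- [CR79] S. Cook and R. Reckhow. The relative efficiency of propositional proof systems. *J. Symb. Log.* 44, 1979.
- [EG25] F. Egidy and C. Glaßer. Optimal proof systems for complex sets are hard to find. *STOC*, 2025.
- [Egi26a] F. Egidy. Recursive jump operators and optimal proof systems. *ICALP*, 2026. arXiv:2606.01242.
- [Egi26b] F. Egidy. The SPARSE-relativization framework and applications to optimal proof systems. arXiv:2602.02294, 2026.
- [FGG+26] N. Fleming, M. Göös, Z. Guan, O. Korten, D. Mitropolsky, T. Pitassi, A. Riazanov, D. Sokolov, T. Yang, and W. Yuan. TFNP in the random oracle model. arXiv:2611.05308, 2026.
- [Hir10] E. A. Hirsch. Optimal acceptors and optimal proof systems. *TAMC*, 2010.
- [HNY17] P. Hubáček, M. Naor, and E. Yogev. The journey from NP to TFNP hardness. *ITCS*, 2017.
- [Kha22] E. Khaniki. New relations and separations of conjectures about incompleteness in the finite domain. *J. Symb. Log.* 87, 2022.
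- [Kha24] E. Khaniki. Jump operators, interactive proofs and proof complexity generators. *FOCS*, 2024.
- [KMT03] J. Köbler, J. Messner, and J. Torán. Optimal proof systems imply complete sets for promise classes. *Inf. Comput.* 184, 2003.
- [KP89] J. Krajíček and P. Pudlák. Propositional proof systems, the consistency of first order theories and the complexity of computations. *J. Symb. Log.* 54, 1989.
- [Kra04] J. Krajíček. Diagonalization in proof complexity. *Fund. Math.* 182, 2004.
- [Lut97] J. H. Lutz. The quantitative structure of exponential time. In *Complexity Theory Retrospective II*, 1997.
- [Mah82] S. R. Mahaney. Sparse complete sets for NP: Solution of a conjecture of Berman and Hartmanis. *J. Comput. Syst. Sci.* 25, 1982.
- [Mes99] J. Messner. On optimal algorithms and optimal proof systems. *STACS*, 1999.
- [Mon26] H. Monroe. Hardness conjectures as information constraints: Does complexity theory need new axioms? arXiv:2606.04257, 2026.
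- [MP91] N. Megiddo and C. H. Papadimitriou. On total functions, existence theorems and computational complexity. *Theor. Comput. Sci.* 81, 1991.
- [Pud15] P. Pudlák. On the complexity of finding falsifying assignments for Herbrand disjunctions. *Arch. Math. Log.* 54, 2015.
- [Pud17] P. Pudlák. Incompleteness in the finite domain. *Bull. Symb. Log.* 23, 2017.
- [Raz94] A. A. Razborov. On provably disjoint NP-pairs. ECCC TR94-006, 1994.
- [Sip82] M. Sipser. On relativization and the existence of complete sets. *ICALP*, 1982.
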